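# q-Gaussian factors with many generators are not free group factors, and they remember their rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer the isomorphism problem for finitely generated $q$-Gaussian factors in the negative. For every nonzero $q\in(-1,1)$ and every sufficiently large finite $d$, the factor $M_q(\mathbb R^d)$ is not a free group factor. For fixed $q\ne0$ and large $d$, it determines $d$ and has trivial fundamental group. In infinite dimension we describe all isomorphisms and obtain $\operatorname{Out}(M_q(H))\cong O(H)$ for $q\neq0$.

## 1. Introduction

Let $-1<q<1$, and let $H$ be a real Hilbert space, always of dimension at least $2$. The $q$-Gaussian algebra $M_q(H)$ of Bożejko and Speicher [BS, BKS] is generated by the field operators $s_q(e)$, $e\in H$. It is a II$_1$ factor [Ri], and $M_0(\mathbb R^d)=L(\mathbb F_d)$. The basic question is whether its isomorphism class depends on $q$. The best previous results are the following.

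* Guionnet and Shlyakhtenko [GS] proved that $M_q(\mathbb R^d)\cong L(\mathbb F_d)$ when $|q|$ is small enough in terms of $d<\infty$.
* For infinite-dimensional $H$, Caspers [Ca], building on [BCKW], proved that $M_q(H)\not\cong M_0(H)$ when $q\ne0$. Ding and Yang [DY] proved that $M_q(H)\cong M_r(H)$ forces $q=r$.
* At $q=0$, the recent preprint [OAI] shows that the isomorphism class does not depend on $d\in\{2,3,\dots,\infty\}$; see also [Sh].

For finite $d$ the problem has remained open beyond small $|q|$; see [DY, §1] and [AJW]. These factors closely resemble free group factors: they are strongly solid [Av] and have Lipschitz conjugate variables [MS]. The results of [Ca, DY] rest on the failure of the Akemann–Ostrand condition, and this condition holds in finite dimension (see [Is, Theorem A]). To our knowledge, no two finitely generated $q$-Gaussian factors were known to be non-isomorphic.

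Fix $q_*\in(0,1)$. We write $N^t$ for the amplification of a II$_1$ factor $N$ by $t>0$.

**Theorem A.** *There is a constant $C_0=C_0(q_*)$ such that, if $0<|q|\le q_*$ and $d\ge C_0|q|^{-5}$, then $M_q(\mathbb R^d)$ is not isomorphic to any amplification of any free group factor.*

**Theorem B.** *For every $\varepsilon>0$ there is $d_0=d_0(q_*,\varepsilon)<\infty$ with the following property. Let $\varepsilon\le|q|\le q_*$, $|r|\le q_*$ and $\dim H\ge d_0$. If $\theta:M_q(H)\to M_r(K)^t$ is an isomorphism, for any $K$ and any $t>0$, then*
$$\dim K=\dim H,\qquad |q-r|<\varepsilon,\qquad |t-1|<\varepsilon .$$
*If $t=1$, there are a unitary $u\in M_r(K)$ and a surjective linear isometry $O:H\to K$ such that*
$$\|u^*\theta(s_q(e))u-s_r(Oe)\|_2\le\varepsilon\|e\|\qquad(e\in H).$$

So, in large rank, the $q$-deformed free group factor problem has the opposite answer to the undeformed one.

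**Corollary C.**

1. *Let $q\ne0$. For all sufficiently large $d$, all $2\le n\le\infty$ and all $t>0$, we have $M_q(\mathbb R^d)\cong M_q(\mathbb R^n)^t$ if and only if $n=d$ and $t=1$.*
2. *If $q\ne r$, then $M_q(\mathbb R^d)$ and $M_r(\mathbb R^d)$ are not stably isomorphic for all sufficiently large $d$.*

In infinite dimension we can let $\varepsilon\to0$. This recovers the theorems of [Ca, DY] and determines every isomorphism.

**Corollary D.** *Let $q\ne0$ and let $H$ be infinite-dimensional. Then $M_q(H)\cong M_r(K)^t$ if and only if $r=q$, $\dim K=\dim H$ and $t=1$. Every automorphism of $M_q(H)$ is, up to an inner automorphism, given by $s_q(e)\mapsto s_q(Oe)$ for a unique $O\in O(H)$.*

The $q$-Gaussian C\*-algebras have unique traces [AJW, BCKW], so they inherit the non-isomorphism results. We do not settle the case of few generators, such as $d=2$, and we do not claim that the exponent $5$ is optimal.

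**Method.** For $q$-Gaussians $x_1,\dots,x_D$, the operator matrix $[x_jx_i-qx_ix_j]$ has norm only $O(\sqrt D)$. In §3 we show that this approximate relation makes the tuple locally rigid, unless the bimodule in which it moves has large spectral radius. In §4 we play this rigidity against the malleable deformation of the target algebra, in the spirit of Popa [Po]. This proves Theorem A. In §5 we bound the relevant spectral radii sharply, and in §6 we deduce Theorem B from the case of equality.

## 2. Preliminaries

Throughout, $|q|,|r|\le q_*$, and $C$ denotes constants depending only on $q_*$.

Let $M=M_q(H)$, with trace $\tau$, and identify $L^2M$ with the $q$-Fock space. A *word* $e_1\otimes\dots\otimes e_m$ with letters in $H$ is then an element of $M$, its Wick product. Words span the algebra of polynomials in the field operators, and the adjoint reverses a word. We extend $s=s_q$ complex-linearly to $H_{\mathbb C}$. Let $P_m$ be the projection onto tensors of length $m$, and put $T_c=\sum_m c^mP_m$.

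Left and right multiplication by $s(e)$ are $L(e)+L(e)^*$ and $R(e)+R(e)^*$, where $L$ and $R$ are the mutually commuting left and right creation operators. They satisfy
$$
\begin{gathered}
L(e)^*L(e')=\langle e,e'\rangle+qL(e')L(e)^*,\qquad T_qL(e)=qL(e)T_q,\\
L(e)^*R(e')=R(e')L(e)^*+\langle e,e'\rangle T_q,
\end{gathered}\tag{1}
$$
and the same relations with $L$ and $R$ exchanged. Isometries of real Hilbert spaces induce trace-preserving embeddings, and orthogonal projections induce conditional expectations [BKS]. We use three further standard facts.

* **(F1)** [Bo] Concatenation $H_q^{\otimes m}\otimes H_q^{\otimes n}\to H_q^{\otimes(m+n)}$ has norm at most $C$, for all $m,n$.
* **(F2)** [Bo] $\|P_m\zeta\|_\infty\le C(m+1)\|\zeta\|_2$. By duality and summation, $\|T_q\zeta\|_\infty\le C\|\zeta\|_1$.
* **(F3)** [EP] The trace of a product of words is the sum, over all pairings of their letters with no pair inside one word, of $q^{\#\text{crossings}}$ times the product of the inner products of paired letters.

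Fix a finite $D\le\dim H$ and put $\delta=D^{-1/2}$. A *frame* is a tuple $x=(s(e_1),\dots,s(e_D))$ with the $e_j$ orthonormal in $H$. We identify a $D$-tuple $z$ in a Hilbert space with an operator defined on $\mathbb C^D$, and put
$$\|z\|_D=\Big(\frac1D\sum_j\|z_j\|^2\Big)^{1/2}=\delta\|z\|_{\rm HS}.$$
For self-adjoint tuples $x,y$ acting on a bimodule, define the self-adjoint operators
$$\Phi_{x,y}\zeta=\frac1D\sum_jx_j\zeta y_j,\qquad \Phi_x=\Phi_{x,x}.$$
For an $M$-bimodule $\mathcal H$, let $\rho(\mathcal H)=\sup_x\|\Phi_x\|_{B(\mathcal H)}$, the supremum being over frames. Call $\mathcal H$ *coarse* if it embeds in a multiple of $L^2M\otimes L^2M$.

**Lemma 1.** *Let $x,y$ be frames.*

*(a) $\|\frac1D\sum_j x_j^2-1\|\le C\delta$.*

*(b) $\|\Phi_{x,y}\|\le C\delta$ on every coarse bimodule.*

*(c) If the tuples $e,e'$ define contractions $\mathbb R^D\to H$, then on $L^2M$*
$$\Big\|\Phi_{s(e),s(e')}-\Big(\frac1D\sum_j\langle e_j,e'_j\rangle\Big)T_q\Big\|\le C\delta .$$

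*(d) For a unit vector $\xi$ in any $M$-bimodule, and $\Phi=\Phi_{x,y}$,*
$$\|\Phi(x\xi)-q\,x(\Phi\xi)\|_D\le C\delta,\qquad \|\Phi(\xi y)-q\,(\Phi\xi)y\|_D\le C\delta .$$

Part (c) is a form of the averaging in [BKS] and [DY, Lemma 2.1].

*Proof.* Write $x_j=s(e_j)$ and $L_j=L(e_j)$. By (F1), the row $(L_1,\dots,L_D)$ has norm at most $C$, also when $e$ is only a contraction. Hence $\sum L_jA_j$ and $\sum A_jL_j^*$ have norm at most $C\sqrt D\max\|A_j\|$ for any operators $A_j$.

This gives (a), since $x_j^2=1+L_j^2+L_j^{*2}+(1+q)L_jL_j^*$. It gives (b), since $L_j\otimes1$ commutes with the right action on $L^2M\otimes L^2M$. For (c), let $A_j$ be right multiplication by $s(e_j')$. By (1),
$$s(e_j)A_j=L_jA_j+A_jL_j^*+\langle e_j,e_j'\rangle T_q,$$
and we average over $j$.

For (d), put $G_{ij}=x_jx_i-qx_ix_j$. By (1),
$$G_{ij}=(L_jL_i-qL_iL_j)+(L_j^*L_i^*-qL_i^*L_j^*)+(1-q^2)L_jL_i^*+(1-q)1_{i=j}.$$
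Each row of each of the matrices $[L_jL_i]_{ij}$, $[L_iL_j]_{ij}$, $[L_jL_i^*]_{ij}$ has norm at most $C$. So these matrices have norm at most $C\sqrt D$. The second bracket defines the adjoint of the matrix defined by the first. Therefore $\|G\|_{M_D(M)}\le C\sqrt D$. The first inequality now follows from
$$\Phi(x_i\xi)-qx_i\Phi\xi=\frac1D\sum_jG_{ij}\xi y_j .$$
The second follows by passing to the conjugate bimodule. ∎

We also need an elementary inequality. Let $a,b$ be self-adjoint elements of a finite von Neumann algebra, and let $\zeta=v|\zeta|\in L^2$. Cauchy–Schwarz applied to $|\zeta|^{1/2}v^*av|\zeta|^{1/2}$ and $|\zeta|^{1/2}b|\zeta|^{1/2}$ gives
$$|\tau(\zeta^*a\zeta b)|\le\tfrac12\tau(a|\zeta^*|a|\zeta^*|)+\tfrac12\tau(b|\zeta|b|\zeta|).\tag{2}$$
Expanding the squares, we obtain the familiar Araki–Yamagami type inequality
$$\|[a,|\zeta^*|]\|_2^2+\|[b,|\zeta|]\|_2^2\le2\|a\zeta-\zeta b\|_2^2.\tag{3}$$

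## 3. Local rigidity

Let $q\ne0$, let $M=M_q(H)\subset\widetilde M$ be an inclusion of II$_1$ factors, and put $\mathcal K=L^2\widetilde M\ominus L^2M$. Fix a frame $x^0$. For $\pi\in\operatorname{Aut}(\widetilde M)$ define
$$\Delta(\pi)=\inf\{\|v\pi(x^0)v^*-x\|_D:\ v\in\mathcal U(\widetilde M),\ x\text{ a frame}\}.$$

**Proposition 2.** *There are constants $C_0(q_*)$ and $D_0(q_*,g)$ such that $\Delta$ omits some value in $(0,1)$ in each of the following cases:*

*(i) $\mathcal K$ is coarse and $D\ge C_0|q|^{-5}$;*

*(ii) $\rho(\mathcal K)\le|q|-2g$ for some $g>0$, and $D\ge D_0(q_*,g)$.*

*Proof.* Regard the $P_m$ as projections on $L^2\widetilde M$. Put $\Pi=T_qE_M$ and $\kappa=\sup_x\|\Phi_x-\Pi\|$. By Lemma 1, $\kappa\le C\delta$ in case (i), and $\kappa\le|q|-g$ in case (ii) once $D$ is large.

We use a small parameter $\epsilon\in(0,1/2)$. In case (i), $\epsilon=(c_1|q|)^{3/2}$, with $c_1$ sufficiently small in terms of $q_*$. In case (ii), $\epsilon$ is sufficiently small in terms of $q_*$ and $g$. We choose $C_0$ and $D_0$ so that $\delta\le\epsilon^{5/3}$.

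Suppose that $\Delta(\pi)=\epsilon/2$. After composing $\pi$ with an inner automorphism, $y=\pi(x^0)$ satisfies $\|y-x\|_D\le\epsilon$ for some frame $x$. Put $\Psi=\Phi_{y,x}$, acting on $L^2\widetilde M$. Then
$$\|(\Psi-\Phi_x)a\|_2\le C\epsilon\|a\|_\infty\qquad(a\in\widetilde M).\tag{4}$$

**Step 1: an operator norm bound.** We claim that
$$\|\Psi-\Pi\|\le\min\Big\{2\kappa+C\epsilon^{2/3},\ \kappa+\frac{C}{\log(1/\epsilon)}\Big\}.\tag{5}$$
By (F2), $|\langle\Pi\zeta,\zeta\rangle|\le C\|\zeta\|_1^2$. Hence $\langle\Phi_x\zeta,\zeta\rangle\le\kappa\|\zeta\|_2^2+C\|\zeta\|_1^2$, and the same holds for $\Phi_y=\pi\Phi_{x^0}\pi^{-1}$. By (2),
$$|\langle(\Psi-\Pi)\zeta,\zeta\rangle|\le\kappa\|\zeta\|_2^2+C\|\zeta\|_1^2.\tag{6}$$

Let $\|\zeta\|_2=1$ and $\ell\ge1$. Decompose $\zeta=\zeta_1+\zeta_2$ orthogonally, with $\zeta_1=\zeta1_{[0,\ell]}(|\zeta|)$. Apply (4) to $\zeta_1$ and (6) to $\zeta_2$. This gives
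$$|\langle(\Psi-\Pi)\zeta,\zeta\rangle|\le\kappa+2|\langle(\Phi_x-\Pi)\zeta_1,\zeta_2\rangle|+C\epsilon\ell+C\|\zeta_2\|_1^2 .$$
The cross term is at most $\kappa$, and $\|\zeta_2\|_1\le1/\ell$. Taking $\ell=\epsilon^{-1/3}$ gives the first bound in (5).

The cross term is also at most $C\ell\|\zeta_2\|_1$, because $\Phi_x-\Pi$ has norm at most $C$ on $\widetilde M$. Since $\int_0^\infty\|\zeta_2\|_1\,d\ell=\|\zeta\|_2^2=1$, some $\ell\in[1,\epsilon^{-1/2}]$ satisfies $\ell\|\zeta_2\|_1\le2/\log(1/\epsilon)$. This gives the second bound.

**Step 2: isolating the eigenvalues $1$ and $q$.** We find a self-adjoint operator $\Psi_0$ and numbers $\mu>0$, $\nu\in(0,1]$ such that
$$
\begin{gathered}
\|\Psi-\Psi_0\|\le\mu,\qquad \Psi_0P_0=P_0,\qquad\|\Psi_0(1-P_0)\|\le q_*,\\
\|(\Psi_0-q)\zeta\|_2\ge\nu\|(1-P_1)\zeta\|_2\qquad(\zeta\in L^2\widetilde M).
\end{gathered}\tag{7}
$$
In case (i), take $\Psi_0=\Pi$, $\mu=C\epsilon^{2/3}$ and $\nu=(1-q_*)|q|$.

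In case (ii), fix $m\ge1$ with $q_*^{m+1}\le g/4$, and put
$$Q=P_0+\dots+P_m,\qquad\Psi_0=\Pi Q+Q^\perp\Psi Q^\perp.$$
For small $\epsilon$, (5) gives $\|Q^\perp\Psi Q^\perp\|\le|q|-g/2$. By (4), (F2) and Lemma 1(c), $\|(\Psi-\Pi)Q\|\le C_g\epsilon$, where $C_g$ depends only on $g$ and $q_*$. So (7) holds with $\mu=2C_g\epsilon$ and $\nu=(1-q_*)g/2$.

In both cases we may assume $\mu\le(1-q_*)/4$. Put
$$\omega=(\delta+\mu\epsilon)/\nu+\epsilon^2 .$$
Then $\omega/\epsilon\le Cc_1$ in case (i), and $\omega/\epsilon=O_{q_*,g}(\epsilon^{2/3})$ in case (ii). We will prove that $\Delta(\pi)\le C\omega$, which contradicts $\Delta(\pi)=\epsilon/2$ for a suitable choice of parameters.

**Step 3: using the approximate relation.** By (7), $\Psi$ has a simple eigenvalue $\lambda$ with $|\lambda-1|\le\mu$, and the rest of its spectrum is at most $q_*+\mu$. Since $\|\Psi1-1\|_2\le C\epsilon$, there is a unit $\lambda$-eigenvector $\xi$ with $\|\xi-1\|_2\le C\epsilon$.

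The tuple $Z=y\xi-\xi x$ satisfies $\|Z\|_D\le C\epsilon$. Apply Lemma 1(d) to $L^2\widetilde M$, with the left action twisted by $\pi$. It gives $\|(\Psi-q\lambda)Z\|_D\le C\delta$. Hence, by (7),
$$\|(1-P_1)Z\|_D\le C(\delta+\mu\epsilon)/\nu.\tag{8}$$

**Step 4: correcting the frame.** Define $X:H_{\mathbb C}\to L^2\widetilde M$ by $Xe=\xi s(e)$. Let $Y:\mathbb C^D\to L^2\widetilde M$ be the tuple $y\xi$. Define $F:\mathbb C^D\to H_{\mathbb C}$ by $s(F_j)=x_j+P_1Z_j$. All three operators have norm at most $C$. Since
$$(Y-XF)_j=(1-P_1)Z_j+(1-\xi)P_1Z_j,$$
(8) and (F2) give $\|Y-XF\|_D\le C\omega$.

For $e,e'\in H$ we have
$$\langle Xe,Xe'\rangle-\langle e,e'\rangle=\tau\big(\xi^*\xi\,(e\otimes e')\big).$$
By (F2), the right side defines a functional of norm at most $C$ on the Hilbert tensor product $H_{\mathbb C}\otimes H_{\mathbb C}$. Thus $\|X^*X-1\|_{\rm HS}\le C$. In the same way, $\|Y^*Y-1\|_{\rm HS}\le C$.

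Put $B=X^*Y$. From $B-F=X^*(Y-XF)+(X^*X-1)F$ we get $\|B-F\|_D\le C\omega$, and so $\|Y-XB\|_D\le C\omega$. From $B^*B-1=Y^*(XB-Y)+(Y^*Y-1)$ we get $\|B^*B-1\|_D\le C\omega$.

The operator $B$ is real, because its coefficients $\tau(s(e)\xi^*y_j\xi)$, $e\in H$, are real. As $D\le\dim H$, we can write $B=O|B|$ with an isometry $O:\mathbb R^D\to H$. Then $\|B-O\|_D\le\|B^*B-1\|_D$. The frame $x'$ given by $O$ therefore satisfies
$$\|y\xi-\xi x'\|_D\le C\omega.\tag{9}$$

**Step 5: replacing $\xi$ by a unitary.** For $\zeta\perp1$ in $L^2\widetilde M$, Lemma 1 and the hypothesis on $\mathcal K$ give
$$\|[x',\zeta]\|_D^2\ge2(1-q_*-C\delta)\|\zeta\|_2^2\ge(1-q_*)\|\zeta\|_2^2 .$$
By (3) and (9), $|\xi|$ is within $C\omega$ of a scalar. It is a positive unit vector, so $\||\xi|-1\|_2\le C\omega$. Write $\xi=v|\xi|$ with $v$ unitary. Then $\|yv-vx'\|_D\le C\omega$, so $\Delta(\pi)\le C\omega$. ∎

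## 4. Deforming the target, and the proof of Theorem A

Let $N=M_r(K)$ and $\widetilde N=M_r(K\otimes\mathbb R^3)$. For a word $a$ and $\alpha\in\mathbb R^3$, let $a^\alpha$ be the word obtained by replacing each letter $e$ by $e\otimes\alpha$. If $\alpha$ is a unit vector, this extends to an isomorphism of $N$ onto a subalgebra $N^\alpha\subset\widetilde N$. Let $E_\alpha:\widetilde N\to N$ be the corresponding conditional expectation.

For unit vectors with $\langle\alpha,\beta\rangle=c$ we have
$$\tau(a^\alpha b^\beta)=\tau(aT_cb).\tag{10}$$
Let $\mathcal H_{\alpha\beta}$ be the closed span of $N^\alpha N^\beta$ in $L^2\widetilde N$, and let $Q_{\alpha\beta}$ be the projection onto it. By (10), this $N$-bimodule depends only on $c$. We denote it by $\mathcal H_c$. Thus $\mathcal H_1=L^2N$ and $\mathcal H_0=L^2N\otimes L^2N$.

**Lemma 3.** *As an $N^\alpha$-$N^\beta$-bimodule, $L^2\widetilde N\ominus\mathcal H_{\alpha\beta}$ is a direct sum of copies of the bimodules $\mathcal H_{cr^m}$, $m\ge1$.*

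*Proof.* For $e\in K$, put $L_e=L(e\otimes\alpha)$ and $R_e=R(e\otimes\beta)$. Put $S=cT_r$ on $L^2\widetilde N$. Let $V_m$ be the space of tensors of length $m$ killed by all $L_e^*$ and $R_e^*$.

By (1), any product of the $L_e$, $R_e$ and their adjoints is a linear combination of terms (creations)$\,S^i\,$(annihilations), with coefficients independent of $c$. So for polynomials $a,b\in N$ there is a one-variable polynomial $f_{a,b}$, independent of $c$, such that
$$\langle a^\alpha wb^\beta,w'\rangle=f_{a,b}(cr^m)\langle w,w'\rangle\qquad(w\in V_m,\ w'\in V_{m'}).$$
Taking $w=w'=1$ shows that $f_{a,b}(c)=\tau(aT_cb)$ for all $c\in[-1,1]$. Hence orthonormal bases of the spaces $V_m$ generate mutually orthogonal copies of $\mathcal H_{cr^m}$, and $V_0=\mathbb C1$ generates $\mathcal H_{\alpha\beta}$.

These copies exhaust $L^2\widetilde N$, by induction on length. Indeed, the orthogonal complement of $V_m$ in length $m$ is densely spanned by the vectors $L_e\zeta=s(e)^\alpha\zeta-L_e^*\zeta$ and $R_e\zeta=\zeta s(e)^\beta-R_e^*\zeta$, with $\zeta$ of length $m-1$. ∎

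From now on, suppose that $q\ne0$ and that $M=M_q(H)$ is isomorphic to $N^t$. Identify $M=p\mathcal Np$, where $\mathcal N=M_k(N)$ and $(\operatorname{Tr}\otimes\tau)(p)=t$. Put $\widetilde{\mathcal N}=M_k(\widetilde N)$ and extend the notation above entrywise. Until further notice, normalize the trace so that $\tau(p)=1$.

An $N$-bimodule $\mathcal H$ gives an $M$-bimodule $pM_k(\mathcal H)p$, which is coarse if $\mathcal H$ is coarse. Put
$$\rho(c)=\rho\big(pM_k(\mathcal H_c)p\big).$$
Here the frames come from the $q$-Gaussian structure, while the bimodules come from the $r$-Gaussian structure.

**Proposition 4.** *If $r=0$, then $D<C_0|q|^{-5}$. For general $r$, if $D\ge D_0(q_*,g)$, then*
$$\sup_{m\ge1}\rho(r^m)>|q|-2g .$$

*Proof.* Fix a unit vector $\beta$, identify $\mathcal N$ with $\mathcal N^\beta$, and put $\widetilde M=p\widetilde{\mathcal N}p$. By Lemma 3 with $\alpha=\beta$, we have $\rho(\mathcal K)\le\sup_{m\ge1}\rho(r^m)$, and $\mathcal K$ is coarse if $r=0$. By Proposition 2, it suffices to show that $\Delta$ takes every value in $(0,1)$. Enlarging $C_0$ and $D_0$, we may assume that $\delta$ is small.

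Let $\sigma_\phi\in\operatorname{Aut}(\widetilde{\mathcal N})$ be induced by rotation through the angle $\phi$ in a plane containing $\beta$. This is the deformation used in [Av]. Choose unitaries $w_\phi$ with $w_\phi\sigma_\phi(p)w_\phi^*=p$, and put
$$\pi_\phi=\operatorname{Ad}(w_\phi)\circ\sigma_\phi|_{\widetilde M}.$$
Changing $w_\phi$ changes $\pi_\phi$ by an inner automorphism, so $\Delta(\pi_\phi)$ depends only on $\phi$.

Projections of equal trace that are $\|\cdot\|_2$-close are conjugate by a unitary $\|\cdot\|_2$-close to $1$. For fixed $\phi$ we may therefore arrange that $w_{\phi'}\to w_\phi$ as $\phi'\to\phi$. Thus $\phi\mapsto\Delta(\pi_\phi)$ is continuous. Clearly $\Delta(\pi_0)=0$.

By Lemma 3 with $\alpha\perp\beta$, the bimodule $L^2\widetilde M$ with left action twisted by $\pi=\pi_{\pi/2}$ is coarse. By Lemma 1(b), for every unitary $v$ and frame $x$,
$$\|v\pi(x^0)v^*-x\|_D^2=2-2\langle\Phi_{\pi(x^0),x}v^*,v^*\rangle\ge2-C\delta\ge1 .$$
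The intermediate value theorem finishes the proof. ∎

Since $M_0(K)=L(\mathbb F_{\dim K})$, the first assertion with $D=d$ is **Theorem A**.

## 5. A sharp bound for $\rho(c)$

We first compare $\mathcal H_c$ with $\mathcal H_0$ for small $c$, in analogy with the Pytlik–Szwarc representations of free groups [PS].

Write $a\odot b$ for elementary tensors in $\mathcal H_0$. Identify $a\odot b$ with the operator $z\mapsto a\tau(bz)$ on $L^2N$, so that $\mathcal H_0$ is the space of Hilbert–Schmidt operators. For words $a,b$ and arbitrary $\alpha,\beta\in\mathbb R^3$, let
$$J_{\alpha\beta}(a\odot b)=a^\alpha\otimes b^\beta$$
be the concatenated word. Extend $J_{\alpha\beta}$ linearly to the span $\mathcal H_0^{\rm alg}$ of these tensors. Then $J_{\alpha\beta}(A)^*=J_{\beta\alpha}(A^*)$. In Lemmas 5 and 6, $\tau$ is the normalized trace of $\widetilde N$.

**Lemma 5.** *Let $l\in\{2,3\}$, and let $\alpha_i,\beta_i\in\mathbb R^3$, $i\in\mathbb Z/l$, satisfy $\langle\beta_i,\alpha_{i+1}\rangle=1$. Suppose that all other inner products between vectors with different indices have modulus at most $c\le1/2$. Then, for $A_i\in\mathcal H_0^{\rm alg}$,*
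$$\big|\tau\big(J_{\alpha_1\beta_1}(A_1)\cdots J_{\alpha_l\beta_l}(A_l)\big)-\operatorname{Tr}(A_1\cdots A_l)\big|\le Cc\prod_i\|A_i\|_2 .$$

*Proof.* Expand by (F3). The letters form $2l$ consecutive blocks around a circle, labelled $\alpha_1,\beta_1,\dots,\alpha_l,\beta_l$. Each chord of a pairing joins blocks with different indices. Its *type* is the pair of blocks it joins. Call the types $(\beta_i,\alpha_{i+1})$ *short* and the others *long*. There are at most nine long types. The pairings without long chords sum to $\operatorname{Tr}(A_1\cdots A_l)$.

Fix the numbers $\mathbf n$ of chords of each long type, with total $|\mathbf n|\ge1$. The inner products in $\mathbb R^3$ contribute a fixed scalar of modulus at most $c^{|\mathbf n|}$. A pairing consists of a division of each block into subwords according to type, together with a bijection between the two subwords of each type. Its crossings are of three kinds.

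1. *Chords that meet four distinct blocks.* They cross exactly when their types interlace. Short types join adjacent blocks and interlace with nothing. So these crossings contribute a power of $r$ depending only on $\mathbf n$.
2. *Chords that share exactly one block.* Their crossings are the inversions of the shuffle that sorts this block into the planar order of types. The sum over shuffles, with weight $r^{\#\text{inversions}}$, is the adjoint of concatenation of at most four Fock spaces. All subword lengths except the short one are fixed. By (F1), this map has norm at most $C$ on the whole Fock space.
3. *Chords of the same type.* The weighted sum over bijections between two subwords $a,b$ is $\tau(ab)=\langle a,b^*\rangle$.

Thus, up to a scalar of modulus at most $c^{|\mathbf n|}$, the contribution of $\mathbf n$ is a full contraction of $l$ Hilbert space tensors of norms at most $C\|A_i\|_2$. No tensor is contracted with itself. Since $l\le3$, such a contraction is the trace of a product of $l$ Hilbert–Schmidt operators. The contribution is therefore at most $Cc^{|\mathbf n|}\prod\|A_i\|_2$.

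Finally, $\sum_{\mathbf n\ne0}c^{|\mathbf n|}\le(1-c)^{-9}-1\le Cc$. ∎

**Lemma 6.** *There is $c_0=c_0(q_*)>0$ with the following properties. Let $\alpha,\beta,\gamma$ be unit vectors whose pairwise inner products have modulus at most $c\le c_0$.*

*(a) $J=J_{\alpha\beta}$ extends to an invertible operator $\mathcal H_0\to\mathcal H_{\alpha\beta}$, and $\|J^*J-1\|\le Cc\le1/2$.*

*(b) $J^{-1}$ is within $Cc$ in norm of a left $N$-modular map, and also of a right $N$-modular map.*

*(c) If $A,B\in\mathcal H_0$ and $J_{\alpha\beta}(A)J_{\beta\gamma}(B)\in L^2\widetilde N$, then*
$$\big\|Q_{\alpha\gamma}\big(J_{\alpha\beta}(A)J_{\beta\gamma}(B)\big)-J_{\alpha\gamma}(AB)\big\|_2\le Cc\|A\|_2\|B\|_2 .$$

*Proof.* (a) The estimate is Lemma 5 with $l=2$. For words $a,b$, the product $a^\alpha b^\beta$ equals $J(a\odot b)$ plus a combination of shorter words of the same form. By induction on length, $J(\mathcal H_0^{\rm alg})$ is the span of these products, which is dense in $\mathcal H_{\alpha\beta}$.

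(b) Choose $\beta'\perp\alpha$ with $\langle\beta,\beta'\rangle=1$. By Lemma 5 and (a), the formula
$$\langle U\xi,B\rangle=\langle\xi,J_{\alpha\beta'}B\rangle\qquad(B\in\mathcal H_0^{\rm alg})$$
defines a bounded operator $U:\mathcal H_{\alpha\beta}\to\mathcal H_0$ with $\|UJ-1\|\le Cc$. Since $\beta'\perp\alpha$, we have $s(e)^\alpha J_{\alpha\beta'}(B)=J_{\alpha\beta'}(s(e)B)$. So $U$ intertwines the left actions of the generators, and hence of $N$. The right action is symmetric.

(c) Pair both vectors with $J_{\alpha\gamma}(G)$, where $G\in\mathcal H_0^{\rm alg}$. By Lemma 5 and continuity in $A$ and $B$, both inner products are within $Cc\|A\|_2\|B\|_2\|G\|_2$ of $\operatorname{Tr}(ABG^*)$. Now use (a). ∎

Parts (a) and (b) persist after tensoring with $L^2(M_k)$. For $\langle\alpha,\beta\rangle=c$ with $|c|\le c_0$, they give $\|J^{-1}\Phi_x-\Phi_xJ^{-1}\|\le C|c|$ for every frame $x$. With Lemma 1(b), we obtain
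$$\rho(c)\le C(\delta+|c|).\tag{11}$$
For $|c|>c_0$ this holds trivially.

We remove the constant in (11) by a tensor power argument, in the spirit of [CHH]. Given $c\in[-1,1]$, take an orthonormal basis $\beta,\beta',\beta''$ of $\mathbb R^3$ and put
$$\alpha=c\beta+\sqrt{1-c^2}\,\beta',\qquad\gamma=c\beta+\sqrt{1-c^2}\,\beta''.$$
Then $\langle\alpha,\gamma\rangle=c^2$. Let $\xi$ be a unit vector in the algebraic span of $p^\alpha\mathcal N^\alpha\mathcal N^\beta p^\beta$. For $\epsilon>0$ put
$$h=E_\beta(\xi^*\xi),\qquad f=(h+\epsilon p)^{1/2},\qquad\xi_1=\xi\,(f^{-1/2})^\beta,\qquad\eta=\xi_1(\xi_1')^*.\tag{12}$$
Here inverses are taken in $M$, and $\xi_1'$ is the image of $\xi_1$ under the automorphism exchanging $\beta'$ and $\beta''$. Thus $\eta$ lies in the $M$-bimodule $p^\alpha L^2(\widetilde{\mathcal N})p^\gamma$.

**Lemma 7.** *We have $\|\eta\|_2\le1$, $\|f\|_2^2=1+\epsilon$ and $\|\xi_1-\xi\|_2\le\|f-p\|_2$. For every frame $x$,*
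$$|\langle\Phi_x\xi,\xi\rangle|^2\le\langle\Phi_x\eta,\eta\rangle\,\langle\Phi_xf,f\rangle,$$
*and both factors on the right are nonnegative.*

*Proof.* Put $\vartheta(a)=E_\beta(\xi^*a^\alpha\xi)$ for $a\in M$. The algebras associated with $\operatorname{span}(\beta,\beta')$ and $\operatorname{span}(\beta,\beta'')$ form a commuting square over $\mathcal N^\beta$. Hence
$$\langle a^\alpha\eta b^\gamma,\eta\rangle=\tau\big(\xi_1^*a^\alpha\xi_1\cdot(\xi_1')^*b^\gamma\xi_1'\big)=\tau\big(f^{-1}\vartheta(a)f^{-1}\vartheta(b)\big).$$
In particular $\|\eta\|_2^2=\tau(h^2f^{-2})\le\tau(h)=1$. The displayed inequality of the lemma is Cauchy–Schwarz applied to
$$\langle\Phi_x\xi,\xi\rangle=\frac1D\sum_j\tau\big(f^{-1/2}\vartheta(x_j)f^{-1/2}\cdot f^{1/2}x_jf^{1/2}\big).$$
Finally, since $h\le f^2$,
$$\|\xi_1-\xi\|_2^2=\tau\big(h(f^{-1/2}-p)^2\big)\le\tau\big(f(p-f^{1/2})^2\big)\le\|f-p\|_2^2.\qquad∎$$

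Lemmas 7, 3 and 1(c) give
$$\rho(c)^2\le(1+C\delta)\sup_{m\ge0}\rho(c^2r^m).\tag{13}$$
Put $\bar\rho(c)=\sup_{|c'|\le c}\rho(c')$. Iterating (13), we get
$$\bar\rho(c)\le(1+C\delta)\,\bar\rho\big(c^{2^i}\big)^{2^{-i}}\qquad(i\ge1).\tag{14}$$
By (11), the right side is at most $(1+C\delta)\big((C\delta)^{2^{-i}}+C^{2^{-i}}c\big)$. Letting $D\to\infty$ and then $i\to\infty$, we conclude that
$$\rho(c)\le|c|+o(1)\quad\text{as }D\to\infty,\tag{15}$$
with an error depending only on $D$ and $q_*$.

## 6. Proof of Theorem B

Consider a sequence of isomorphisms $M_q(H)\cong M_r(K)^t$ with $\liminf|q|>0$ and $\dim H\to\infty$, infinite dimensions being allowed. We suppress the index. It suffices to show that, along a subsequence, $\dim H=\dim K$ and the errors in Theorem B tend to zero. Choose finite $D\le\dim H$ with $D\to\infty$.

### Step 1: equality holds in (15)

By Proposition 4 and (15),
$$|q|-o(1)\le\sup_{m\ge1}\rho(r^m)\le|r|+o(1).\tag{16}$$
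In particular, $\liminf|r|>0$.

We claim that $\dim K\to\infty$. If $c^2\dim K<1$, then $T_c$ is Hilbert–Schmidt on $L^2N$. So $a\otimes b^{\rm op}\mapsto\tau(aT_cb)$ extends to a normal state on $N\mathbin{\bar\otimes}N^{\rm op}$, and $\mathcal H_c$ is coarse. If $\dim K$ were bounded along a subsequence, then (14) with a fixed large $i$ and Lemma 1(b) would give $\bar\rho(q_*)\to0$. This contradicts (16).

The hypotheses and the desired conclusions are now symmetric in the two factors. Applying (16) in both directions gives $|q|-|r|\to0$. After passing to a subsequence and possibly exchanging the factors, we may assume that $t\le1$. Thus $M=pNp$ with $p\in N$.

By (15), $\rho(r^m)\le q_*|r|+o(1)$ uniformly in $m\ge2$. So (16) gives $\rho(r)=|r|+o(1)$. For the same reason, (13) shows that the equality $\rho(c)=|c|+o(1)$ passes from $c$ to $c^2$ when $c$ stays away from zero. Hence, for each fixed $i\ge1$,
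$$\rho(c)=c+o(1),\qquad c=r^{2^i}.\tag{17}$$

### Step 2: an almost extremal vector comes from two unitaries

Fix a large $i$, so that $c=r^{2^i}\le c_0$. Since $c$ stays away from zero along the sequence, any $o(1)$ term is eventually smaller than any given power of $c$. All estimates in this step hold far enough along the sequence.

By (17), choose a frame $x$ and a unit vector $\xi$ as in Lemma 7 with $|\langle\Phi_x\xi,\xi\rangle|=c+o(1)$. Form (12) with $\epsilon\to0$, and put $Q=Q_{\alpha\gamma}$. Lemma 3, (15) and Lemma 1(c) give
$$
\begin{aligned}
\langle\Phi_x\eta,\eta\rangle&\le c^2\big(\|Q\eta\|_2^2+q_*\|Q^\perp\eta\|_2^2\big)+o(1),\\
\langle\Phi_xf,f\rangle&\le\tau(f)^2+q_*\|f-\tau(f)p\|_2^2+o(1).
\end{aligned}
$$
By Lemma 7, the product of the left sides is at least $c^2-o(1)$. This forces $\|Q\eta\|_2\to1$ and $\|f-p\|_2\to0$. Consequently,
$$\|\xi_1-\xi\|_2\to0,\qquad\|E_\beta(\xi^*\xi)-p\|_1\to0,\qquad\|E_\alpha(\xi\xi^*)-p\|_1\to0.\tag{18}$$
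The last limit follows by applying the same argument to $\xi^*$, with $\alpha$ and $\beta$ exchanged.

*From now on we use the normalized trace of $\widetilde N$.* This multiplies the preceding $L^2$-norms by $\sqrt t$.

Write $\xi_1=J_{\alpha\beta}(A)$. Then $\|A\|_2^2\le t(1+Cc)$ and $\eta=J_{\alpha\beta}(A)J_{\beta\gamma}(A^*)$. By Lemma 6(a),(c),
$$\sqrt t\,(1-c)\le\|Q\eta\|_2\le(1+Cc)\|A\|_{\rm op}\|A\|_2+Cc\|A\|_2^2 .$$
Since $t\le1$, it follows that
$$1-Cc\le\|A\|_{\rm op}^2\le\|A\|_2^2\le t(1+Cc).\tag{19}$$
So $t\ge1-Cc$, and $A$ is close to a rank-one operator. More precisely, there are unit vectors $a,b\in L^2N$ with
$$\|J_{\alpha\beta}^{-1}\xi-a\odot b\|_2\le C\sqrt c .$$

For $z$ in the unit ball of $N$, Lemma 6(a),(b) now gives
$$|\langle z^\alpha\xi,\xi\rangle-\tau(zaa^*)|\le C\sqrt c .$$
By (18) and (19), $\|aa^*-1\|_1\le C\sqrt c$. Write $a=|a^*|u$ with $u\in N$ unitary. Then $\|a-u\|_2^2\le\|aa^*-1\|_1\le C\sqrt c$. Using the right action, we likewise find a unitary $v\in N$ with $\|b-v\|_2^2\le C\sqrt c$.

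Apply Lemma 6(c) to the triple $(\alpha,\gamma,\beta)$ and the operators $u\odot1$ and $1\odot v$. It gives $\|u^\alpha v^\beta-J_{\alpha\beta}(u\odot v)\|_2\le Cc$. Altogether,
$$\|\xi-u^\alpha v^\beta\|_2\le Cc^{1/4}.$$

On $\mathcal H_{\alpha\beta}$, the operator $\Phi_x$ vanishes off the corner determined by $p$, so it has norm at most $2c$. Using (10), $\tau(x_j)=0$ and $\|x_j\|_2\le1$, we obtain
$$c(1-Cc^{1/4})\le\Big|\frac1D\sum_j\tau\big(u^*x_ju\;T_c(vx_jv^*)\big)\Big|\le\frac cD\sum_j\|P_1^N(u^*x_ju)\|_2+c^2.\tag{20}$$
Here and below, a superscript $M$ or $N$ specifies which Fock space structure is used.

### Step 3: the first chaos spaces almost coincide

Let $i\to\infty$ slowly along the sequence. By (19) and (20), $t\to1$, and there are frames $x$ and unitaries $u\in N$ with $\|(1-P_1^N)(u^*xu)\|_D\to0$. Conjugating the isomorphism by $u$, we may assume $u=1$.

Define a contraction $V:H\to K$ by $s_r(Ve)=P_1^Ns_q(e)$. Writing $x_j=s_q(e_j)$, we have
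$$\|(x_j-s_r(Ve_j))_j\|_D\to0,\qquad\frac1D\sum_j\|Ve_j\|^2\to1.$$
Apply Lemma 1(c) in $M$ to $(e_j)$, and in $N$ to $(Ve_j)$. Comparing the two averaging operators on a bounded element gives
$$\|T_q^Mz-T_r^Nz\|_2\le o(1)\|z\|_\infty,\quad\text{uniformly in }z\in M.\tag{21}$$
We use (21) three times.

First, take $z=x_j$, with $j$ chosen so that $\|x_j-s_r(Ve_j)\|_2\to0$. This gives $q-r\to0$.

Second, take $z=s_q(e)$ for an arbitrary $e\in H$. Then $\|(T_r^N-r)z\|_2\le o(1)\|e\|$. The eigenvalue $r$ is at distance at least $(1-q_*)|r|$ from the rest of the spectrum of $T_r^N$. Hence
$$\|s_q(e)-s_r(Ve)\|_2\le o(1)\|e\|,\quad\text{uniformly in }e\in H.\tag{22}$$
In particular, $\|V^*V-1\|\to0$.

Third, let $e'\in K$ be a unit vector and take $z=ps_r(e')p$. Then $\|z-s_r(e')\|_2=o(1)$, so $\|(T_q^M-q)z\|_2=o(1)$. As before, $z$ is within $o(1)$ of $P_1^Mz$, which equals $s_q(e)$ for some $e\in H$. By (22), $\|e'-Ve\|=o(1)$, uniformly in $e'$. So eventually no unit vector is orthogonal to the closed range of $V$.

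Thus $V$ is eventually invertible, and $\dim H=\dim K$. Its polar part $O$ satisfies $\|V-O\|\to0$. Now (22) gives the last assertion of Theorem B. ∎

## 7. Proofs of the corollaries

*Proof of Corollary C.* For (1), apply Theorem B with $q_*=\varepsilon=|q|$. It gives $n=d$, so $t$ lies in the fundamental group of $M_q(\mathbb R^d)$. Theorem B also shows that this subgroup of $\mathbb R_{>0}$ is bounded, so it is trivial.

For (2), we may assume $q\ne0$. Take $q_*=\max(|q|,|r|)$ and $\varepsilon=\min(|q|,|q-r|)$. ∎

*Proof of Corollary D.* Theorem B applies for every small $\varepsilon$, which proves the first assertion.

Suppose that a unitary $w\in M_q(H)$ and $O,O'\in O(H)$ satisfy
$$\|s(Oe)w-ws(O'e)\|_2\le\epsilon\|e\|\qquad(e\in H).$$
Square this inequality, average over an orthonormal $D$-tuple, and let $D\to\infty$ in Lemma 1(c). This gives
$$1-\epsilon^2/2\le|\langle T_qw,w\rangle|\le1-(1-|q|)\|w-\tau(w)\|_2^2 .\tag{23}$$
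So $w$ is within $C\epsilon$ of a scalar of modulus one.

Given an automorphism $\theta$, take $(u_n,O_n)$ from Theorem B with $\varepsilon=2^{-n}$, for large $n$. Apply (23) to $w=u_n^*u_{n+1}$. After adjusting phases, the $u_n$ converge in $\|\cdot\|_2$ to a unitary $u$. The $O_n$ then converge in norm to some $O\in O(H)$, and $\theta(s(e))=us(Oe)u^*$ for all $e$.

Uniqueness of $O$ follows from (23) with $\epsilon=0$. This outerness statement is also in [Is, Corollary G]. ∎
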